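\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{thmC}{Theorem~C}

\title{The Strong Subnormalizer Conjecture for Groups with Elementary Abelian Sylow Subgroups}
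\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
I prove the strong picky and subnormalizer conjectures for every finite
group with elementary abelian Sylow $p$-subgroups, together with their
global and $p$-section versions. A single bijection, with one sign for each
character, matches the character values of the group with those of the
subgroup on all the relevant $p$-sections at once. For abelian Sylow
subgroups of larger exponent, I prove the same statement on a smaller set
of sections. The proof does not use the classification of finite simple
groups. It recovers character values as $p$-adic limits from numbers of
covers of curves, and shows that the covers which do not come from the
subgroup disappear in the limit.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper connects a question about character tables with the geometry of
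covers of curves. The question is the one that Alperin \cite{alp} called
the main problem of block theory: to find rules that compute the character
values of a finite group $G$ from its $p$-local subgroups. Brauer
\cite{bra} found such rules at the $p$-singular elements when $|G|_p=p$.
Moret\'o \cite{mor} has recently proposed a rule for arbitrary groups.

For a subset $\cA\subseteq G$, let $\Irr^{\cA}(G)$ be the set of
irreducible characters that are not identically zero on $\cA$. The
\emph{subnormalizer} $\Sub_G(x)$ of a $p$-element $x$ is the subgroup
generated by all $y\in G$ such that $\langle x\rangle$ is subnormal in
$\langle x,y\rangle$. It contains $\bC_G(x)$, and it contains $\bN_G(P)$ for
every Sylow $p$-subgroup $P$ containing $x$. If there is only one such $P$,
then $x$ is called \emph{picky} and $\Sub_G(x)=\bN_G(P)$
\cite[Lemma~4.1]{mor}. For abelian Sylow subgroups, the prediction of
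\cite[Section~4]{mor} is the following.

\begin{conj}[The strong subnormalizer conjecture]
Let $G$ be a finite group with abelian Sylow $p$-subgroups, and let $x\in G$
be a $p$-element. There is a bijection
$f:\Irr^x(G)\to\Irr^x(\Sub_G(x))$ with $\chi(1)_p=f(\chi)(1)_p$ and
$\chi(x)=\pm f(\chi)(x)$ for all $\chi$.
\end{conj}

For picky $x$ this is the \emph{strong picky conjecture}. Moret\'o also asks
for one bijection that serves all picky elements
\cite[Conjecture~2.5]{mor}, and for one that serves a whole $p$-section or
reduced $p$-section \cite[Conjectures~4.4 and~4.6]{mor}.

The known results on these conjectures, with or without the hypothesis on
Sylow subgroups, concern particular families. For $p$-solvable groups and
odd $p$, Moret\'o, Navarro and Rizo \cite{mnr} proved the strong picky
conjecture, and Souza \cite{sou} proved the strong subnormalizer conjecture
in several cases, including $p$-length one. Mart\'inez Madrid \cite{mar}
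treated symmetric groups. Malle \cite{mal} and Malle and Schaeffer Fry
\cite{ms} treated groups of Lie type. Sporadic groups and simple groups
with noncyclic TI Sylow subgroups are covered in \cite{mor}. The
$p$-section version is proved in \cite[Theorem~4.7]{mor} when $|G|_p=p$,
and an extension to cyclic Sylow subgroups is attributed there to Rizo.

The main result of this paper settles all these conjectures for elementary
abelian Sylow subgroups of any rank, with no other hypothesis on the group
or the prime. I write $h_p$ for the $p$-part of an element $h$.

\begin{thmA}
Let $G$ be a finite group with an elementary abelian Sylow $p$-subgroup
$P$. Let $\bN_G(P)\leq H\leq G$, and put
$$
\cA=\{h\in H\mid \bC_G(h_p)\leq H\}.
$$
Then there are a bijection $f:\Irr^{\cA}(G)\to\Irr^{\cA}(H)$ and signs
$\varepsilon_\chi$ such that, for every $\chi\in\Irr^{\cA}(G)$:
\begin{enumerate}[label=(\arabic*)]
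\item $\chi(h)=\varepsilon_\chi f(\chi)(h)$ for all $h\in\cA$;
\item $\chi(1)_p=f(\chi)(1)_p$ and
      $\chi(1)_{p'}\equiv\varepsilon_\chi f(\chi)(1)_{p'}\pmod p$;
\item the block of $f(\chi)$ induces the block of $\chi$.
\end{enumerate}
\end{thmA}

\begin{corB}
Let $G$ be a finite group with elementary abelian Sylow $p$-subgroups.
\begin{enumerate}[label=(\arabic*)]
\item The strong subnormalizer conjecture holds for every $p$-element of $G$.
\item The strong global picky conjecture, and Conjectures~4.4 and~4.6 of
      \cite{mor} on $p$-sections, hold for $G$.
\item If $G$ has a picky element, then $G$ satisfies the McKay conjecture
      with the degree congruences of Isaacs and Navarro \cite{in}.
\end{enumerate}
\end{corB}

Theorem~A says that the generalized decomposition matrices of $G$ and $H$
at a $p$-element $x\in\cA$ have the same nonzero rows, up to order and
signs. This is more than the definition of an isotypy \cite{bro} provides
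at $x$, since an isotypy allows a change of basic set in $\bC_G(x)$.

Theorem~A is the case $a=1$ of a result on all abelian Sylow subgroups.

\begin{thmC}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $P$, and let
$\bN_G(P)\leq H<G$. Let $p^a$ be the exponent of the permutation group
induced by $P$ on the cosets of $H$, and write $h^\circ=(h_p)^{p^{a-1}}$.
Then the conclusions of Theorem~A hold for
$$
\cA=\{h\in H\mid \bC_G(h^\circ)\leq H\}.
$$
\end{thmC}

Here $a\geq1$, by the Frattini argument. When $a>1$, Theorem~C falls short
of the conjecture, because it may omit elements $h$ with
$\bC_G(h_p)\leq H$. I have not been able to remove this restriction.

The proof uses neither the classification of finite simple groups nor any
reduction to simple groups. Frobenius's formula counts the $G$-covers of a
curve of genus $g$ with $n$ branch points. In it, the degree of $\chi$ occurs
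only through $(|G|/\chi(1))^N$, where $N=2g-2+n$. When $N$ tends to $0$
$p$-adically, the degrees disappear and the values remain. It is then enough
to show that the covers which do not come from $H$ lie in Galois orbits
whose lengths are highly divisible by $p$. To such a cover I attach a small
nonempty set of points on the curve modulo $p$, its \emph{tails}. The tails
never meet the branch points, however these move. A family of divisors with
this property has degree divisible by $N$, up to a bounded factor.

The strategy of deducing a local-global statement from the $p$-divisibility
of numbers of covers is due to OpenAI's proof of the blockwise Alperin weight
conjecture \cite{oai}, which credits Chen \cite{che} for the viewpoint. That
proof also uses connectedness of the special fibre, and the fact that an
extension whose degree has small $p$-part loses few of the directions in
which the branch points move. It works with curves of genus one and large
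index, and it counts characters. To reach values I use curves of every genus
$g\geq2$, and a different source of divisibility, given by
Proposition~\ref{prop:local} and Lemmas~\ref{lem:repel} and~\ref{lem:divisor}.
Logarithmic differentials and tails come from the work of Kato \cite{kat},
Raynaud \cite{ray} and Wewers \cite{wew,wew2} on wild ramification and stable
reduction. Lemma~\ref{lem:split} is modelled on the decomposition theorems
for $p$-adic differential equations \cite{ked}. No result from these works
is needed below.

Section~2 studies covers of a formal disc. Section~3 defines and bounds the
tails, and Section~4 deduces the divisibility theorem. Section~5 turns this
into character theory and proves the results stated above. Section~6
discusses the hypotheses.

\section{Covers of a formal disc}

Throughout, $k=\overline{\mathbb F}_p$, and $\cO$ is a complete discrete
valuation ring of characteristic zero with residue field $k$, containing the
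$|G|$-th roots of unity. Its fraction field $K$ is embedded in $\mathbb C$.
All rings and schemes below are excellent, so normalization is finite and
commutes with henselization and completion.

In Sections~2--4, $G$ has abelian Sylow $p$-subgroups of exponent $p^a>1$,
and $x^\circ=(x_p)^{p^{a-1}}$ for $x\in G$.

\subsection{Logarithmic derivatives}\label{sub:log}

Let $F\supseteq K$ be a complete discretely valued field with residue field
$\kappa_F$ of characteristic $p$. A derivation $\partial$ of $F$ is
\emph{logarithmic} if it preserves the valuation ring and its maximal ideal.
Equivalently, $\partial u/u$ is integral for all $u\in F^\times$. It extends
uniquely to $\overline F$. It remains logarithmic on the maximal tame
extension $F^{\rm t}$, because this field is obtained from the maximal
unramified extension by adjoining $p'$-th roots of a uniformizer.

Let $\varphi:\Gal(\overline F/F)\to G$ be a continuous homomorphism. Its
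\emph{wild inertia group} $Q=\varphi(\Gal(\overline F/F^{\rm t}))$ is a
$p$-group, and so is abelian. For $\lambda\in\Irr(Q)$, Kummer theory gives
$y_\lambda\in\overline F^\times$ on which $\Gal(\overline F/F^{\rm t})$ acts
through $\lambda\circ\varphi$. Since $y_\lambda^{p^a}\in F^{\rm t}$, the
element
$$
p^a\,\partial y_\lambda/y_\lambda=\partial(y_\lambda^{p^a})/y_\lambda^{p^a}
$$
is an integral element of $F^{\rm t}$. We denote its residue by
$\Phi_\lambda(\partial)\in\kappa_F^{\rm sep}$.

Multiplying $y_\lambda$ by a nonzero element of $F^{\rm t}$ changes the
displayed element by a multiple of $p^a$. So $\Phi_\lambda(\partial)$ is well
defined, and
$$
\Phi_{\lambda\mu}(\partial)=\Phi_\lambda(\partial)+\Phi_\mu(\partial).
$$
It is linear in $\partial$ over the valuation ring of $F$. The absolute Galois
group of $\kappa_F$ permutes the elements $\Phi_\lambda(\partial)$.

The group $Q$ does not change if $F$ is replaced by a complete extension with
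ramification index one and separable residue extension. Indeed, the tensor
product of a separable and a purely inseparable residue extension is a field,
so a totally wild extension keeps its degree, ramification index and
inseparable degree. If $\partial$ extends logarithmically, the
$\Phi_\lambda(\partial)$ do not change either.

\subsection{A splitting lemma}

Let $(A,\fm)$ be a complete noetherian local ring with separably closed
residue field $\kappa$ of characteristic $p$, and let $\partial$ be a
derivation of $A$. A \emph{$\Theta$-module} is a finite $A$-module $V$ with an
additive map $\Theta:V\to V$ such that
$$
\Theta(uv)=p^a\partial(u)v+u\Theta(v)\qquad(u\in A,\ v\in V).
$$
Then $\Theta$ acts $\kappa$-linearly on $V/\fm V$.

\begin{lemma}\label{lem:split}
Every $\Theta$-module has a decomposition
$V=\bigoplus_{c\in\overline\kappa}V_c$ into $\Theta$-modules such that
$\Theta$ has no eigenvalue other than $c$ on $V_c/\fm V_c$. Every $A$-linear
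map commuting with $\Theta$ respects these decompositions.
\end{lemma}

\begin{proof}
For $1\leq s\leq p^i$, the number $\binom{p^i}{s}p^s$ is divisible by $p^i$.
By the Leibniz rule, $\Theta^{p^i}$ is therefore $A$-linear on $V/p^iV$. It
generates a finite commutative $A$-algebra of endomorphisms, which is a
product of local rings. Since $\kappa$ is separably closed, the factors
correspond to the eigenvalues $c^{p^i}$ of $\Theta^{p^i}$ on $V/\fm V$.

Commutation with $\Theta$ is a derivation of this algebra, so it kills the
idempotents. We obtain a $\Theta$-stable decomposition of $V/p^iV$ indexed by
$c$. It is the primary decomposition for $\Theta^{p^i}$. So it is functorial,
and it is unchanged when this operator is replaced by its $p$-th power. The
decompositions are thus compatible as $i$ varies, and we pass to the limit.
\end{proof}

\subsection{Central monodromy}

Assume in addition that $A$ is a normal domain containing $\cO$. Let
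$\varphi$ be a continuous homomorphism from the absolute Galois group of its
fraction field to $G$, with image $M$. Let $B$ be the integral closure of $A$
in the corresponding Galois extension. We call $\partial$ \emph{admissible}
if it preserves every height one prime of $A$ that contains $p$ or ramifies
in $B$.

Fix a height one prime $\fP$ containing $p$. Let $F$ be the completion of the
fraction field at $\fP$, and let $Q\leq M$ be its wild inertia group. Since
$A/\fP$ is a complete local domain, its integral closure in
$\kappa_F^{\rm sep}$ is local. So an element $u$ of this integral closure has
a value $u(0)\in\overline\kappa$.

\begin{proposition}\label{prop:local}
Let $\partial$ be admissible.
\begin{enumerate}[label=(\arabic*)]
\item Every $\Phi_\lambda(\partial)$ is integral over $A/\fP$.
\item The subgroup
$Z(\partial)=\bigcap\{\ker\lambda\mid\Phi_\lambda(\partial)(0)=0\}$ of $Q$ is
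central in $M$.
\item Suppose that $A=R[[t]]$ and $\partial=t\,d/dt$. If $\gamma\in M$
generates an inertia group above the prime $(t)$, then
$Z(\partial)=\langle\gamma^\circ\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta=p^a\partial$ act on the fraction field of $B$. It commutes with
$M$. At a height one prime not containing $p$, either $B/A$ is unramified, or
it is tame and $\partial$ is logarithmic. Since $B$ is normal, $\Theta$
preserves $B[1/p]$.

Let $\widetilde F$ be the completion of the fraction field of $B$ at the
chosen prime above $\fP$, and put $F_1=\widetilde F\cap F^{\rm t}$. We may
choose the $y_\lambda$ so that
$$
\widetilde F=\bigoplus_{\lambda\in\Irr(Q)}F_1y_\lambda .
$$
The lattice $\bigoplus\cO_{F_1}y_\lambda$ is stable under $\Theta$. There is
such a lattice at each of the finitely many height one primes of $B$ above
$p$. Hence $V=\sum_{j\geq0}\Theta^j(B)$ is contained in $p^{-m}B$ for some
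$m$. By the Leibniz rule it is an $A$-module. So $V$ is an $M$-stable
$\Theta$-module with $V[1/p]=B[1/p]$. By Lemma~\ref{lem:split}, $M$ preserves
every $V_c$.

Let $\lambda\in\Irr(Q)$, and choose any $c$ such that the
$\lambda$-eigenspace $U$ of $Q$ in $V_c$ is nonzero. Such a $c$ exists,
because $\lambda$ occurs in $B[1/p]$. We have $U\subseteq F_1y_\lambda$, and
we may take $y_\lambda$ to be an element of $U$ of least valuation. Sending
$u$ to the residue of $u/y_\lambda$ maps $U$ onto a nonzero finite
$A/\fP$-submodule $\overline U$ of $\kappa_F^{\rm sep}$. On $\overline U$, the
operator $\Theta$ acts as multiplication by $\Phi_\lambda(\partial)$. This
proves (1). Since $\overline U$ is a subquotient of $V_c$,
Lemma~\ref{lem:split} also gives
$$
c=\Phi_\lambda(\partial)(0).
$$
The map $\lambda\mapsto\Phi_\lambda(\partial)(0)$ is a homomorphism with
kernel $\Irr(Q/Z(\partial))$. It follows that the nonzero $V_c[1/p]$ are
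exactly the eigenspaces of $Z(\partial)$ in $B[1/p]$. The group $M$ acts
faithfully and preserves each of them, which proves (2).

For (3), let $e$ be the order of $\gamma$, and let $\Sigma$ be an algebraic
closure of the fraction field of $R$. Embed $B$ in $\Sigma[[t^{1/e}]]$ so
that $\gamma$ multiplies $t^{1/e}$ by a primitive $e$-th root of unity. Let
$U\neq0$ be an eigenspace of $\gamma$ in $V_c$, and let $\nu$ be the least
exponent of $t$ occurring in $U$. Taking the coefficient of $t^\nu$ gives a
nonzero quotient of $U$ on which $\Theta$ acts as $p^a\nu$. So $c$ is the
residue of $p^a\nu$. Therefore $c=0$ if and only if $p^{a-1}\nu$ is
$p$-integral, that is, if and only if $\gamma^\circ$ acts trivially on $U$.
Thus $V_0[1/p]$ is the fixed ring of both $\gamma^\circ$ and $Z(\partial)$,
and Galois theory gives (3).
\end{proof}

\section{The tails of a generic cover}

Let $X$ be a smooth projective curve over $\cO$, with geometrically connected
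fibres of genus $g\geq2$. Let $S\subseteq X^n$ be the complement of the
diagonals. Write $K(S)$ and $k(S)$ for the function fields of its two fibres.
The projections give disjoint sections $s_1,\ldots,s_n$ of $X\times S\to S$.

A \emph{$G$-cover} over a field $E\supseteq K(S)$ is a continuous
homomorphism
$$
\varphi:\pi_1(X_E\setminus\{s_1,\ldots,s_n\})\longrightarrow G .
$$
Let $\gamma_i$ be the image of a generator of an inertia group at $s_i$. The
image of the geometric fundamental group is the \emph{geometric monodromy
group}. This section and the next one prove the following.

\begin{theorem}\label{thm:divisible}
Given $G$, $g$ and $j$, there is an integer $m$ with the following property.
Suppose that $p^m$ divides $2g-2+n$. Let $\Omega$ be a finite $G$-set, and let
$\varphi$ be a $G$-cover over a finite extension $E$ of $K(S)$ such that
\begin{enumerate}[label=(\roman*)]
\item each $\gamma_i^\circ$ fixes exactly one point of $\Omega$;
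\item the geometric monodromy group fixes no point of $\Omega$.
\end{enumerate}
Then $p^j$ divides $[E:K(S)]$.
\end{theorem}

For the rest of this section, $n\geq2$ and $\varphi$ satisfies (i) and (ii).

\subsection{Definition of the tails}

Let $\cH$ be the normalization of $S$ in $E$, and put $\cC=X\times\cH$. Fix
an irreducible component of the special fibre of $\cH$. Let $\Lambda$ be the
local ring at its generic point, with uniformizer $\pi$ and residue field
$l$. Put
$$
r=\dim_l\Omega^1_{l/k(S)}.
$$
Then $p^r=[l:k(S)l^p]$ divides $[l:k(S)]$.

Let $F$ be the completion of $E(X)$ along the special fibre $X_l$ of
$X_\Lambda$. Restricting $\varphi$ to $F$, we obtain a subgroup $M_F\leq G$
and its wild inertia group $Q\trianglelefteq M_F$.

For a closed point $b\in X_l$, let $A_b$ be the completed strict
henselization of $X_\Lambda$ at $b$. Its only height one prime above $p$ is
$(\pi)$. The completion of its fraction field at $(\pi)$ is an extension of
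$F$ with ramification index one and separable residue extension. We extend
this inclusion to algebraic closures. Then $\varphi$ gives a monodromy group
$M_b\leq G$ over $A_b$. By Section~\ref{sub:log}, Proposition~\ref{prop:local}
applies to $A_b$ with the same $Q$ and the same $\Phi_\lambda$.

If $b=\bar s_i$ is the reduction of $s_i$, then $A_b$ has the form $R[[t]]$,
where $t=0$ is an equation of $s_i$. The derivation $t\,d/dt$ is admissible.
So $Q$ contains a conjugate of $\gamma_i^\circ$, by
Proposition~\ref{prop:local}(3). As $Q$ is abelian, (i) shows that $Q$ fixes
exactly one point $\alpha\in\Omega$. Hence $M_F$ fixes $\alpha$. The set of
\emph{tails} is
$$
T=\{\,b\in X_l\text{ closed}\mid M_b\text{ does not fix }\alpha\,\},
$$
and we put $\deg T=\sum_{b\in T}[l(b):l]$.

Let $\cY$ be the normalization of $\cC$ in the finite \'etale $E(X)$-algebra
attached to $\Omega$. Since $M_F$ fixes $\alpha$, this point corresponds to a
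prime divisor $X'\subseteq\cY$. It maps birationally onto the closure of
$X_l$, and $\cY\to\cC$ is \'etale at its generic point. The connected
components of $\cY\otimes A_b$ correspond to the $M_b$-orbits on $\Omega$,
and the preimage of $X'$ lies in the component of $\alpha$. Therefore
\begin{equation}\label{eq:tail}
b\in T\iff \cY\to\cC\text{ is not \'etale at the point of $X'$ above $b$.}
\end{equation}

\begin{lemma}\label{lem:nonempty}
The set $T$ is finite and nonempty.
\end{lemma}

\begin{proof}
Finiteness follows from \eqref{eq:tail}. Suppose that $T$ is empty, and make
the base change to the completion of $\Lambda$. Then $\cY\to\cC$ is \'etale
along $X'$, so $X'$ is open and closed in the special fibre of $\cY$. By
properness, it is the special fibre of an open and closed subscheme. This
subscheme is finite \'etale of degree one over the curve. So the geometric
monodromy group has a fixed point, contrary to (ii).
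\end{proof}

\subsection{The number of tails}

\begin{lemma}\label{lem:few}
If $n\geq r+2$, then $\deg T\leq|G|(r+2)$.
\end{lemma}

\begin{proof}
Choose $\tau\in K(X)$ that is an \'etale coordinate over $\cO$ at the generic
point of $X_k$, and put $\tau_i=\tau(s_i)$. The derivations
$\partial/\partial\tau_i$ of $K(S)$ preserve $\Lambda_0=\Lambda\cap K(S)$,
and they extend to $E$. By Nakayama's lemma, $\Omega^1_{\Lambda/\Lambda_0}$ is
generated by $d\pi$ and $r$ elements $dz_1,\ldots,dz_r$. Solving $r+1$ linear
equations, we find
$$
\xi=\sum_{i=1}^{r+2}\xi_i\,\frac{\partial}{\partial\tau_i}
\quad\text{with}\quad \xi\pi=\xi z_1=\cdots=\xi z_r=0,
$$
where all $\xi_i$ lie in $\Lambda$ and one of them is a unit. The map
$\Lambda\to E/\Lambda$ induced by $\xi$ is a $\Lambda_0$-derivation that kills
$\pi$ and the $z_i$, so it is zero. Thus $\xi$ preserves $\Lambda$.

Extend $\xi$ to $E(X)$ by letting it kill $K(X)$. It is then logarithmic on
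$F$, and it extends to every $A_b$. It is admissible on $A_b$ unless $b$ is
one of $\bar s_1,\ldots,\bar s_{r+2}$.

Consider $b=\bar s_i$ with $i\leq r+2$, and put $t=\tau-\tau_i$. The
derivation $\xi'=\xi+\xi_i\,d/dt$ kills $t$ and $\pi$, so it is admissible.
By linearity,
$$
t\,\Phi_\lambda(\xi)=t\,\Phi_\lambda(\xi')-\xi_i\,\Phi_\lambda(t\,d/dt).
$$
By Proposition~\ref{prop:local}(1), $t\,\Phi_\lambda(\xi)$ is integral at $b$,
with value $-\xi_i\Phi_\lambda(t\,d/dt)(0)$. Take $i$ such that $\xi_i$ is a
unit. Then Proposition~\ref{prop:local}(3) shows that
$$
Z=\bigcap\{\ker\lambda\mid\Phi_\lambda(\xi)=0\}
$$
contains a conjugate of $\gamma_i^\circ$. So $\alpha$ is the only fixed point
of $Z$.

Let $\delta$ be the product of the nonzero elements among the
$\Phi_\lambda(\xi)$. It is Galois invariant, so $\delta\in l(X)^\times$. Its
poles lie among $\bar s_1,\ldots,\bar s_{r+2}$ and have order at most
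$|G|-1$. Its zeros therefore have total degree at most $(|G|-1)(r+2)$.

Suppose that $b$ is neither a zero of $\delta$ nor one of these $r+2$ points.
The factors of $\delta$ are integral at $b$, so all of them have nonzero value
there. By Proposition~\ref{prop:local}(2), $Z$ is central in $M_b$. Hence
$M_b$ fixes $\alpha$, and $b\notin T$.
\end{proof}

\subsection{Tails avoid the branch points}

The next lemma concerns every specialization of the branch points in $S$, and
not only their generic position.

\begin{lemma}\label{lem:repel}
The closure of $T$ in $\cC$ does not meet any of the sections $s_i$.
\end{lemma}

\begin{proof}
Let $b'\in X'$ be a closed point whose image $b\in\cC$ lies on $s_i$. We show
that $\cY\to\cC$ is \'etale at $b'$. This is enough, by \eqref{eq:tail},
because the non-\'etale locus is closed and the map is finite.

The completed local ring of $\cC$ at $b$ is $A=R[[t]]$. Here $R$ is a
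completed local ring of $\cH$, so it is a normal domain with residue field
$k$, and $t=0$ is an equation of $s_i$. Let $M\leq G$ be the monodromy group
over $A$. No other section passes through $b$. So a height one prime of $A$
that ramifies or contains $p$ is either $(t)$ or is generated by a prime of
$R$. Thus $t\,d/dt$ is admissible.

The completed local ring of $\cY$ at $b'$ corresponds to an $M$-orbit
$\Omega'\subseteq\Omega$. It has a height one prime above the generic point of
$X'$, and it is \'etale over $A$ there. Let $\fP$ be the prime of $A$ below
it. Then a wild inertia group above $\fP$ fixes a point of $\Omega'$. By
Proposition~\ref{prop:local}, this group contains a conjugate of
$\gamma_i^\circ$ that is central in $M$. That element has only one fixed
point, which must then be fixed by $M$. Hence $|\Omega'|=1$, as required.
\end{proof}

\section{Divisors that avoid the branch points}

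The following lemma is the source of the number $2g-2+n$. It is in the spirit
of Franchetta's problem on divisors of the generic curve.

\begin{lemma}\label{lem:divisor}
Let $n\geq2$, and let $\Delta$ be a divisor on $X_k\times S_k$ whose support
does not meet any section $s_i$. If $\Delta$ has degree $d$ on the generic
fibre over $S_k$, then $2g-2+n$ divides $2gd$.
\end{lemma}

\begin{proof}
We work over $k$. Let $L$ be a line bundle on a power of $X$. For a set $J$ of
indices, let $d_J(L)$ be its degree on a curve along which the coordinates in
$J$ are equal and move, while the others are fixed. Put
$c_{ij}=d_i+d_j-d_{ij}$. By the theorem of the cube \cite[Section~6]{mum}, a
line bundle on $X^3$ is a product of pullbacks from the three double
products. Hence, for distinct indices,
\begin{equation}\label{eq:cube}
d_{hij}=d_h+d_i+d_j-c_{hi}-c_{hj}-c_{ij}.
\end{equation}
For $L$ on $X^n$, define
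$$
\ell_i(L)=2g\,d_i(L)-\sum_{j\neq i}c_{ij}(L).
$$
The diagonal $x_i=x_j$ has $d_i=d_j=1$ and $c_{ij}=2g$, and its other numbers
$d_h$ and $c_{hh'}$ vanish. So $\ell_i$ vanishes on all diagonals, and hence
on every line bundle that is trivial on $S$.

Let $L$ be the line bundle of the closure of $\Delta$ in $X\times X^n$, where
the first factor has index $0$. From now on, $d_i$ and $c_{ij}$ without an
argument refer to $L$, so $d_0=d$. Let $L_i$ be the restriction of $L$ to the
locus $x_0=x_i$, which we identify with $X^n$. By hypothesis, $L_i$ is trivial
on $S$.

Fix $h\neq i$ in $\{1,\ldots,n\}$. From \eqref{eq:cube} we get
\begin{align*}
d_i(L_i)&=d+d_i-c_{0i}, & c_{ij}(L_i)&=c_{ij}+c_{0j}\quad(j\neq i),\\
d_i(L_h)&=d_i, & c_{ih}(L_h)&=c_{ih}+c_{0i},
\end{align*}
and $c_{ij}(L_h)=c_{ij}$ for $j\neq h,i$. Therefore
$$
0=\ell_i(L_i)-\ell_i(L_h)=2gd-\sum_{j=1}^nc_{0j}-(2g-2)c_{0i}.
$$
Since $g\geq2$, all the $c_{0i}$ are equal to one integer $c$, and
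$2gd=(2g-2+n)c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisible}]
We may assume that $j\geq1$. Choose $m$ with $p^m>2g\,p^j|G|(j+1)$. If $p^m$
divides $2g-2+n$, then $n\geq j+1$.

The degree $[E:K(S)]$ is a sum of multiples of the residue degrees
$[l:k(S)]$, one for each component of the special fibre of $\cH$. Suppose that
one of these residue degrees is not divisible by $p^j$. For that component,
$r<j$. Lemmas~\ref{lem:nonempty} and~\ref{lem:few} then give
$$
1\leq\deg T\leq|G|(j+1).
$$
Push the closure of $T$ forward to $X_k\times S_k$. We obtain a divisor of
degree $[l:k(S)]\deg T$ on the generic fibre. By Lemma~\ref{lem:repel}, it
avoids the sections. By Lemma~\ref{lem:divisor}, $p^m$ divides
$2g\,[l:k(S)]\deg T$. This contradicts the choice of $m$.
\end{proof}

\section{From covers to character values}

We now use the notation of Theorem~C. We may assume that $\cA$ is nonempty.
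Let $\Omega$ be the set of cosets of $H$ in $G$. We write $\omega_\chi$ for the
central character of $\chi$, and $\lambda_B$ for its reduction when $\chi$
lies in the block $B$. For block theory we refer to \cite{nav}, and for Brauer
pairs to \cite{ab}.

\subsection{Central elements supported on the sections}

\begin{lemma}\label{lem:unique}
If $h\in\cA$, $x\in G$ and $(h^\circ)^x\in H$, then $x\in H$. Thus $h^\circ$
fixes exactly one point of $\Omega$, and $|G:H|\equiv1\pmod p$.
\end{lemma}

\begin{proof}
After conjugating $h$ in $H$ and multiplying $x$ by elements of $H$, we may
assume that $h^\circ$ and $(h^\circ)^x$ lie in $P$. By Burnside's fusion lemma,
$x\in\bC_G(h^\circ)\bN_G(P)\subseteq H$.
\end{proof}

For $h\in\cA$, put
$$
z_h=\sum_{x\in G}h^x,\qquad\text{so that}\qquad
\omega_\chi(z_h)=\frac{|G|}{\chi(1)}\chi(h).
$$
Let $\mathcal Z$ be the set of $K$-linear combinations of the $z_h$ that lie
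in $\cO G$. Since $\bC_G(h_p)\leq H$ for $h\in\cA$, the conjugates of $\cA$
form a union of $p$-sections of $G$. The elements of $\mathcal Z$ are the
central elements of $\cO G$ supported on these sections.

For $z=\sum_{x\in G} z(x)x$, let $z'=\sum_{x\in H}z(x)x$. By
Lemma~\ref{lem:unique}, $z_h'=\sum_{x\in H}h^x$. Also $z\mapsto z'$ maps
$\mathcal Z$ onto the set of central elements of $\cO H$ supported on $\cA$.

\begin{lemma}\label{lem:unit}
There is $w\in\mathcal Z$ such that $\omega_\chi(w)$ and $\omega_\psi(w')$ are
units for all $\chi\in\Irr^{\cA}(G)$ and all $\psi\in\Irr^{\cA}(H)$.
\end{lemma}

\begin{proof}
Since $k$ is infinite, it suffices to treat one character at a time. The
argument is the same for $G$ and $H$. So let $\chi(h)\neq0$ with $h\in\cA$, let
$B$ be the block of $\chi$, and put $x=h_p$. By \cite[Corollary~5.9]{nav}, $x$
lies in a defect group $D$ of $B$. Let $(D,e)$ be a maximal $B$-Brauer pair.
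Let $e_x$ be the block idempotent of $\cO\bC_G(x)$ with $(x,e_x)\in(D,e)$. Put
$$
z=\sum yu,
$$
where $(y,u)$ runs over the $G$-conjugates of $(x,e_x)$. Block idempotents are
supported on $p$-regular elements, so $z\in\mathcal Z$.

We have $\lambda_B(z)=\lambda_e(\Br_D(z))$, and only the pairs with
$y\in\bC_G(D)$ contribute to $\Br_D(z)$. The terms with $y\notin D$ add up to a
central element supported on elements whose $p$-part is not in $D$. The
canonical character of $e$ vanishes on such elements, so $\lambda_e$ kills this
sum. A term with $y\in D$ contributes $1$ if $(y,u)\in(D,e)$, and $0$
otherwise. Since $D$ is abelian, $\bN_G(D,e)$ controls the fusion of these
pairs. Hence $\lambda_B(z)$ is the length of the $\bN_G(D,e)$-orbit of $x$.
This is prime to $p$.
\end{proof}

\subsection{Counting covers}

For $z_1,\ldots,z_n\in\mathcal Z$, define
\begin{equation}\label{eq:count}
\mathcal F_G(g;z_1,\ldots,z_n)=\frac1{|G|}\sum z_1(\gamma_1)\cdots z_n(\gamma_n).
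\end{equation}
The sum runs over the tuples of elements of $G$ that satisfy
$$
[x_1,y_1]\cdots[x_g,y_g]\gamma_1\cdots\gamma_n=1 .
$$
Frobenius's formula \cite[Appendix~A]{lz} states that
\begin{equation}\label{eq:frobenius}
\mathcal F_G(g;z_1,\ldots,z_n)=\sum_{\chi\in\Irr(G)}
\left(\frac{|G|}{\chi(1)}\right)^{2g-2}\prod_{i=1}^n\omega_\chi(z_i).
\end{equation}
We define $\mathcal F_H$ in the same way.

\begin{proposition}\label{prop:congruence}
Given $g\geq2$ and $j$, there is $m$ such that
$$
\mathcal F_G(g;z_1,\ldots,z_n)-\mathcal F_H(g;z_1',\ldots,z_n')\in
\frac{p^j}{|G|}\,\cO
$$
whenever $n\geq1$, $p^m$ divides $2g-2+n$, and
$z_1,\ldots,z_n\in\mathcal Z$.
\end{proposition}

\begin{proof}
Consider the tuples that give a nonzero term in \eqref{eq:count}. For these,
each $\gamma_i^\circ$ has exactly one fixed point in $\Omega$, by
Lemma~\ref{lem:unique}. So the entries of a tuple have at most one common
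fixed point. The tuples with a given common fixed point are conjugate to the
tuples in $H$, and there are $|G:H|$ points. Hence the tuples with a common
fixed point contribute exactly $\mathcal F_H(g;z_1',\ldots,z_n')$.

Choose a curve $X$ of genus $g$ as in Section~3, and a point $x_0\in X(K)$. Let
$\Pi$ be the geometric fundamental group of
$X_{K(S)}\setminus\{s_1,\ldots,s_n\}$, based at $x_0$. By Riemann's existence
theorem, the tuples are the continuous homomorphisms $\Pi\to G$. The point
$x_0$ splits the arithmetic fundamental group as
$\Pi\rtimes\Gal(\overline{K(S)}/K(S))$. So this Galois group acts on the
tuples. It preserves the subgroup that a tuple generates. It also preserves
the conjugacy class of each $\gamma_i$, because the $s_i$ are rational and $K$
contains the $|G|$-th roots of unity.

Take a tuple with a nonzero term and no common fixed point, and let $E$ be the
fixed field of its stabilizer. The homomorphism $\Pi\to G$ extends to
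$\Pi\rtimes\Gal(\overline{K(S)}/E)$, trivially on the second factor. Compose it
with the map from $G$ onto the permutation group induced on $\Omega$, whose
Sylow $p$-subgroups are abelian of exponent $p^a$. By
Theorem~\ref{thm:divisible}, applied to that group, $p^j$ divides $[E:K(S)]$.
This is the length of the orbit of the tuple, and the terms of
\eqref{eq:count} are constant on orbits.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~C]
Take $w=\sum_{h\in\cA}c_hz_h$ as in Lemma~\ref{lem:unit}. For $\chi$ in
$\Irr^{\cA}(G)$ or in $\Irr^{\cA}(H)$, put $\beta_\chi=\sum c_h\chi(h)$. The
numbers
$$
u_\chi=\omega_\chi(w)=\frac{|G|}{\chi(1)}\beta_\chi,
\qquad
u_\psi=\omega_\psi(w')=\frac{|H|}{\psi(1)}\beta_\psi,
$$
for $\chi\in\Irr^{\cA}(G)$ and $\psi\in\Irr^{\cA}(H)$, are units. In
particular, $\beta_\chi$ and $\beta_\psi$ are nonzero.

Fix $g\geq2$, $s\geq0$ and $h_1,\ldots,h_s\in\cA$. Let $N=2g-2+n$, with $n>s$.
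Apply \eqref{eq:frobenius} to $z_{h_1},\ldots,z_{h_s}$ and $n-s$ copies of $w$.
The characters that vanish on $\cA$ contribute nothing, and we obtain
$$
\sum_{\chi\in\Irr^{\cA}(G)}u_\chi^{N}\,\beta_\chi^{2-2g}
\prod_{i=1}^s\frac{\chi(h_i)}{\beta_\chi}.
$$
The same formula holds for $H$.

Let $q$ be a power of $p$ such that the residues of all the $u_\chi$ and
$u_\psi$ lie in $\mathbb F_q$. For a unit $u$, let $[u]$ be the $p'$-root of
unity with the same residue. Take $N=eq^m$ with $e\geq1$ fixed, and let $m$ tend
to infinity. Then $u_\chi^N$ tends to $[u_\chi]^e$, and
Proposition~\ref{prop:congruence} gives
\begin{equation}\label{eq:moments}
\sum_{\chi\in\Irr^{\cA}(G)}[u_\chi]^e\beta_\chi^{2-2g}
\prod_{i=1}^s\frac{\chi(h_i)}{\beta_\chi}
=\sum_{\psi\in\Irr^{\cA}(H)}[u_\psi]^e\beta_\psi^{2-2g}
\prod_{i=1}^s\frac{\psi(h_i)}{\beta_\psi}.
\end{equation}

Attach to each character in these sums the point
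$$
\bigl([u_\chi],\ \beta_\chi^{-2},\ (\chi(h)/\beta_\chi)_{h\in\cA}\bigr)
\in K^\times\times K^\times\times K^{\cA}.
$$
This gives two finite multisets, one for $G$ and one for $H$. By
\eqref{eq:moments}, every polynomial divisible by the first two coordinates has
the same sum over both. These coordinates are nonzero, so such polynomials
interpolate any function on the points involved. The two multisets are
therefore equal.

Choose a bijection $f$ that matches the points. Then
$\beta_\chi=\varepsilon_\chi\beta_{f(\chi)}$ for a sign $\varepsilon_\chi$, and
the last coordinates give (1). The first coordinate shows that the rational
number
$$
\frac{u_\chi}{u_{f(\chi)}}=\varepsilon_\chi\,|G:H|\,\frac{f(\chi)(1)}{\chi(1)}
$$
is a $p$-adic unit congruent to $1$ modulo $p$. Together with
Lemma~\ref{lem:unique}, this gives (2).

Finally, let $B$ and $b$ be the blocks of $\chi$ and $f(\chi)$. Some defect
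group $D$ of $b$ contains $h_p$ for some $h\in\cA$. So $\bC_G(D)\leq H$, and
$b^G$ is defined. For $z\in\mathcal Z$, statement (1) gives
$$
\omega_\chi(z)=\frac{u_\chi}{u_{f(\chi)}}\,\omega_{f(\chi)}(z'),
$$
and hence $\lambda_B(z)=\lambda_b(z')=\lambda_{b^G}(z)$. Let $e_B$ be the
idempotent of $B$. By Brauer's second main theorem, multiplication by $e_B$
preserves the space of central elements supported on a given $p$-section. So
$we_B\in\mathcal Z$, and $\lambda_{b^G}(we_B)=\lambda_B(we_B)\neq0$. Thus
$b^G=B$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem~A]
If $H=G$, take the identity map. Otherwise, apply Theorem~C with $a=1$.
\end{proof}

\begin{proof}[Proof of Corollary~B]
By Theorem~A(1), $f$ restricts to a bijection
$\Irr^{\mathcal B}(G)\to\Irr^{\mathcal B}(H)$ for every subset $\mathcal B$ of
$\cA$. It preserves zeros and fields of values at each element of
$\mathcal B$.

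Given $x\in P$, take $H=\Sub_G(x)$. This subgroup contains $\bN_G(P)$ and
$\bC_G(x)$. So $\cA$ contains $xy$ for every $p$-regular $y\in\bC_G(x)$. This
gives (1) and the two conjectures on $p$-sections.

Now take $H=\bN_G(P)$. The centralizer of a picky element of $P$ normalizes
$P$, so $\cA$ contains all these elements. This completes (2). Characters of
$p'$-degree do not vanish on $p$-elements. If there is a picky element, $f$
therefore restricts to a bijection $\Irr_{p'}(G)\to\Irr_{p'}(\bN_G(P))$, and
Theorem~A(2) gives (3).
\end{proof}

\section{Final remarks}

The proof explains the role of the subnormalizer in the cases that it covers.
When $P$ is elementary abelian, a cover of a $p$-adic disc with a single branch
point has its whole monodromy in the centralizer of the $p$-part of the local
monodromy. At the generic point of the curve modulo $p$, the monodromy
normalizes a $p$-subgroup containing that element. Both groups lie in the
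subnormalizer. The signs appear because $2-2g$ is even, so that
\eqref{eq:moments} determines only $\beta_\chi^2$.

Some hypothesis on $P$ is necessary, since the strong picky conjecture fails at
the involutions of the Suzuki groups \cite[Theorem~3.2]{mor}. In the proof,
commutativity is what provides the $\Theta$-stable lattice in
Proposition~\ref{prop:local}.

The exponent enters at the same place. The operator $p^a\partial$ detects only
$\gamma^\circ$, and so the proof of Lemma~\ref{lem:repel} says nothing when
$\gamma_p$ has order less than $p^a$. The arguments of Section~5 have no such
limitation. A positive answer to the following question would therefore extend
Theorem~A and Corollary~B to all groups with abelian Sylow $p$-subgroups.

\begin{question}
Does Theorem~\ref{thm:divisible} remain true if hypothesis \textup{(i)} is
imposed on the $p$-part of $\gamma_i$, instead of on $\gamma_i^\circ$?
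\end{question}

\end{document}
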